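\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\s}{\sigma}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title{Sharp Alexandrov--Fenchel inequalities for $(k+1)$-convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Alexandrov--Fenchel inequality, quermassintegral, curvature quotient flow, Hessian quotient equation}
\subjclass[2020]{Primary 53C42; Secondary 52A40, 35J60, 53E10}

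\begin{abstract}
We study the Alexandrov--Fenchel inequalities for domains in $\R^{n+1}$ that need not be convex or star-shaped. We show that, for $1\le k\le n-1$, the normalized mean curvatures of every bounded smooth $(k+1)$-convex domain $\Omega$ satisfy
\[
\Big(\frac1{|\Sp^n|}\int_{\partial\Omega}H_{k-1}\Big)^{\frac1{n-k+1}}
\le\Big(\frac1{|\Sp^n|}\int_{\partial\Omega}H_k\Big)^{\frac1{n-k}},
\]
with equality only for balls. It follows that all the quermassintegral inequalities of Chang and Wang hold with the constants of the ball. The proof uses an elliptic approximation of the gradient flow with speed $H_{k+1}/H_k$, together with a sharp lower bound for the determinant of the Newton tensor.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega\subset\R^{n+1}$, $n\ge2$, be a \emph{domain}, by which we mean a nonempty bounded open set with smooth boundary $\Sigma$. We do not assume that $\Omega$ is connected. Write $\nu$ for the outer unit normal, $h=D\nu$ for the second fundamental form and $\kappa=(\kappa_1,\dots,\kappa_n)$ for the principal curvatures. The \emph{$j$-th mean curvature} is $H_j=\s_j(\kappa)/\binom nj$, where $\s_j$ is the $j$-th elementary symmetric function. With $\omega_n=|\Sp^n|$, the normalized \emph{quermassintegrals} are
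\[
\A_{-1}(\Omega)=\frac{n+1}{\omega_n}|\Omega|,\qquad
\A_j(\Omega)=\frac1{\omega_n}\int_\Sigma H_j\,d\mu\quad(0\le j\le n).
\]
A ball of radius $r$ has $\A_j=r^{n-j}$.

For convex $\Omega$, the Alexandrov--Fenchel inequalities state that
\begin{equation}\label{AF}
\A_l(\Omega)^{\frac1{n-l}}\le\A_k(\Omega)^{\frac1{n-k}},\qquad -1\le l<k\le n-1.
\end{equation}
The case $(l,k)=(-1,0)$ is the isoperimetric inequality, which holds for all domains. The case $(l,k)=(0,1)$ is Minkowski's inequality. As soon as $k\ge1$ a curvature condition is needed, and it is expressed through the G\aa rding cones
\[
\Gamma_m^+=\{\kappa\mid \s_1(\kappa)>0,\dots,\s_m(\kappa)>0\}.
\]
We call $\Omega$ \emph{$m$-convex} if $\kappa\in\overline{\Gamma_m^+}$ on $\Sigma$, and \emph{strictly $m$-convex} if $\kappa\in\Gamma_m^+$ on $\Sigma$.

The problem of proving \eqref{AF} under such a condition goes back to Trudinger \cite{T94}. His argument for $k$-convex domains is incomplete, as explained in \cite{GL}. One line of later work adds a global hypothesis. Guan--Li \cite{GL} proved \eqref{AF} for star-shaped $k$-convex domains; see \cite{WY} for another proof, \cite{Li} for spiral-star-shaped domains and \cite{SW} for an axisymmetric class. Huisken treated outward minimizing domains when $k=1$; see \cite{GL,AFM}. Li--Li \cite{LL1} obtained the case $(l,k)=(n-2,n-1)$ for strictly $(n-1)$-convex hypersurfaces diffeomorphic to $\Sp^n$. In $\R^3$, all global hypotheses were removed very recently \cite{FM,LL2}.

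A second line of work uses no global hypothesis and asks instead for one more degree of convexity. By optimal transport, Chang--Wang \cite{CW13} showed that $(k+1)$-convex domains satisfy \eqref{AF} up to a constant factor depending on $n$ and $k$. For $l=-1$ the optimal constant was found by Chang--Wang \cite{CW14} when $k\le2$, and by Qiu \cite{Qiu} for all $k$. For $l\ge0$ the constants in the literature are not sharp; see the recent accounts in \cite{SW,LL1}. The decisive case is $l=k-1$, because the consecutive inequalities imply all the others.

Our main theorem settles the question of the optimal constant for every pair $(l,k)$ and in every dimension.

\begin{thm}\label{main}
Let $1\le k\le n-1$ and let $\Omega\subset\R^{n+1}$ be a $(k+1)$-convex domain. Then
\begin{equation}\label{consec}
\A_{k-1}(\Omega)^{\frac1{n-k+1}}\le\A_k(\Omega)^{\frac1{n-k}}.
\end{equation}
Consequently \eqref{AF} holds for every $-1\le l<k$. For each such $l$, equality holds if and only if $\Omega$ is a ball.
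\end{thm}

These domains may have complicated topology and need not be outward minimizing; see Section~\ref{sec:ex}. For an $m$-convex domain with $m\le n-1$, Theorem~\ref{main} gives the chain
\[
\A_{-1}^{\frac1{n+1}}\le\A_0^{\frac1n}\le\dots\le\A_{m-1}^{\frac1{n-m+1}}.
\]
Trudinger's original statement asks for one further link, namely $\A_{m-1}^{1/(n-m+1)}\le\A_m^{1/(n-m)}$. We do not prove this last link, and for $n\ge3$ it remains open. By H\"older's inequality it would imply the following weaker sharp inequality, which we do prove and which is the main tool of the paper.

\begin{thm}\label{main2}
Let $1\le m\le n$ and let $\Omega\subset\R^{n+1}$ be a strictly $m$-convex domain. Then
\begin{equation}\label{frac}
\frac1{\omega_n}\int_\Sigma H_m^{\frac mn}H_{m-1}^{1-\frac mn}\,d\mu\le\A_m(\Omega)^{1+\frac1n},
\end{equation}
and balls give equality.
\end{thm}

Our flow is a hypersurface analogue of one in the work of Ge--Wang--Wei \cite{GWW} on the $\s_k$-Yamabe problem. They divide the gradient of a curvature functional by the preceding symmetric function, so that the speed of the gradient flow becomes a concave quotient, and they work with a perturbation of this flow. We use the corresponding quotient speed for $\A_k$.

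We also draw on several other sources. Andrews--Hu--Li \cite{AHL} derived \eqref{AF} for strictly convex hypersurfaces from smooth contracting flows. Topping \cite{Top} and Schulze \cite{Sch} proved isoperimetric inequalities by following a contracting flow through its singularities, and elliptic regularization of level set flows goes back to Evans--Spruck \cite{ES}. The analytic half of Theorem~\ref{main2}, Proposition~\ref{abp}, is a variant of Serre's inequality for divergence-free tensors \cite{Serre} and of an inequality of Pham \cite{Pham}, who applied Brendle's ABP method \cite{Br} to Newton tensors. What we add is the determinant bound of Lemma~\ref{det}, the monotonicity of the Alexandrov--Fenchel deficit that follows from it, and an approximation that makes this monotonicity rigorous.

\medskip
\noindent{\it Organization of the paper.}
Section~2 recalls the quotient operator and outlines the proof. In Section~3 we construct a perturbed flow by solving Hessian quotient equations. Section~4 contains the proof of Theorem~\ref{main2} and shows that the deficit is almost monotone along the perturbed flow. Theorem~\ref{main} is proved in Section~5. The examples of Section~6 illustrate the curvature assumption.

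\section{The idea of proof}

\subsection{The quotient operator}

For a symmetric $N\times N$ matrix $M$, the expressions $\s_j(M)$ and $M\in\Gamma_m^+$ refer to its eigenvalues. Let $T_j(M)=\partial\s_{j+1}/\partial M$ be the Newton tensor. If $e$ is a unit vector and $M'$ is the restriction of the quadratic form $M$ to $e^\perp$, then
\begin{equation}\label{newton}
\begin{gathered}
\tr T_j(M)=(N-j)\s_j(M),\qquad \tr(T_j(M)M)=(j+1)\s_{j+1}(M),\\
\langle T_j(M)e,e\rangle=\s_j(M'),\qquad
\s_{j+1}(M+t\,e\otimes e)=\s_{j+1}(M)+t\s_j(M').
\end{gathered}
\end{equation}
We use the following standard facts; see \cite{Ga,CNS,HS}. The cone $\Gamma_m^+$ is open and convex and contains the positive definite matrices, and $\s_m$ vanishes on its boundary. If $M\in\Gamma_m^+$, then $T_{m-1}(M)>0$ and $M'\in\Gamma_{m-1}^+$. For vectors $\kappa,z\in\Gamma_m^+\subset\R^n$ we have G\aa rding's inequality
\begin{equation}\label{garding}
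\frac1m\sum_i\frac{\partial H_m}{\partial\kappa_i}(\kappa)\,z_i\ge H_m(\kappa)^{\frac{m-1}m}H_m(z)^{\frac1m}
\end{equation}
and Newton's inequalities
\begin{equation}\label{NM}
\frac{H_1(\kappa)}{H_0(\kappa)}\ge\frac{H_2(\kappa)}{H_1(\kappa)}\ge\dots\ge\frac{H_m(\kappa)}{H_{m-1}(\kappa)}.
\end{equation}
Any equality in \eqref{NM} forces $\kappa_1=\dots=\kappa_n$. Finally, we need the property of quotients on which \cite{GWW} is built.

\begin{lem}[\cite{HS,GLW}]\label{quot}
For $2\le m\le N$, the function $\s_m/\s_{m-1}$ is concave on the cone $\Gamma_{m-1}^+$ of symmetric matrices, and it does not decrease when a nonnegative matrix is added. Being homogeneous of degree one, it is superadditive.
\end{lem}

The Newton tensors of a Euclidean Hessian, and those of $h$ on $\Sigma$, are divergence free. If $\Sigma$ moves with outward normal speed $v$, then
\begin{equation}\label{var}
\frac d{ds}\A_j=\frac{n-j}{\omega_n}\int_\Sigma H_{j+1}v\,d\mu,\qquad 0\le j\le n-1.
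\end{equation}
For these facts see \cite{R1,R2}.

\subsection{A gradient flow}

Fix $1\le k\le n-1$ and set
\[
F=\frac{H_{k+1}}{H_k},\qquad r=\A_k^{\frac1{n-k}},\qquad \D=r^{n-k+1}-\A_{k-1}.
\]
Then \eqref{consec} says that the deficit $\D$ is nonnegative. By \eqref{var},
\begin{equation}\label{varD}
\frac d{ds}\D=\frac{n-k+1}{\omega_n}\int_\Sigma(rH_{k+1}-H_k)\,v\,d\mu.
\end{equation}
Up to a constant, the gradient flow of $\A_k$ for the metric $\int_\Sigma H_kv^2\,d\mu$ is
\begin{equation}\label{flow}
\partial_tX=-F\nu .
\end{equation}
Along this flow,
\[
\frac d{dt}\A_k=-\frac{n-k}{\omega_n}\int_\Sigma H_kF^2\,d\mu,\qquad
\frac d{dt}\D=-\frac{n-k+1}{\omega_n}\int_\Sigma H_{k+1}(rF-1)\,d\mu .
\]
A strictly $(k+1)$-convex domain shrinks under \eqref{flow}, and $\D$ should tend to zero as the domain disappears. So we want the last integral to be nonnegative.

This sign would follow from the Cauchy--Schwarz inequality if we knew \eqref{AF} for the pair $(k,k+1)$. For $(k+1)$-convex domains, however, that is exactly the open link mentioned in the Introduction. Our observation is that the weaker inequality \eqref{frac}, with $m=k+1$, already gives the sign (Corollary~\ref{sign}).

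The other difficulty is that \eqref{flow} may develop singularities long before the domain disappears. We therefore never solve \eqref{flow}. We replace it by the level sets of a smooth function whose speed is close to $F$ in an integral sense.

\section{A perturbed quotient flow}

Throughout this section $\Omega$ is strictly $(k+1)$-convex and contained in the ball $B_R(0)$, and $\e>0$ is fixed. For $(n+1)\times(n+1)$ matrices put
\[
Q(M)=c\,\frac{\s_{k+2}(M)}{\s_{k+1}(M)},\qquad c=\frac{k+1}{n-k}.
\]
The constant is chosen so that $F=c\,\s_{k+1}(\kappa)/\s_k(\kappa)$. We call $w\in C^\infty(\overline\Omega)$ \emph{admissible} if $D^2w\in\Gamma_{k+2}^+$ on $\overline\Omega$. The perturbed flow consists of the level sets of a solution of
\begin{equation}\label{pert}
Q\big(D^2u+\e^{-1}Du\otimes Du\big)=1\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Sigma .
\end{equation}
Formally, as $\e\to0$ this becomes $|Du|F=1$, the level set form of \eqref{flow}. In terms of $w=e^{u/\e}$, equation \eqref{pert} reads $\e Q(D^2w)=w$. An approximate solution is enough for us.

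\begin{prop}\label{exist}
There is an admissible function $w>0$ such that $w=1$ and $Dw\ne0$ on $\Sigma$, $w<1$ in $\Omega$, all critical points of $w$ are nondegenerate, and
\begin{equation}\label{approx}
w<\e Q(D^2w)<w+w^{k+2}\qquad\text{on }\overline\Omega .
\end{equation}
\end{prop}

The only nonlinear existence result that we use is the smooth case of a theorem of Trudinger.

\begin{thm}[{\cite[Theorem 1.1]{T95}}]\label{tru}
Let $0\le q<p\le N$ and let $U\subset\R^N$ be a strictly $(p-1)$-convex domain. For every positive $\psi\in C^\infty(\overline U)$ and every $\phi\in C^\infty(\partial U)$ there is $w\in C^\infty(\overline U)$ with $D^2w\in\Gamma_p^+$ on $\overline U$ such that $\s_p(D^2w)/\s_q(D^2w)=\psi$ in $U$ and $w=\phi$ on $\partial U$.
\end{thm}

We apply it with $(N,p,q)=(n+1,k+2,k+1)$.

\begin{proof}[Proof of Proposition~\ref{exist}]
Call $(w,\psi)\in C(\overline\Omega)^2$ a \emph{limit pair} if it is a uniform limit of pairs $(w_j,\e Q(D^2w_j))$ with $w_j$ admissible. Put $a=1/(2\e Q(I))$ and $C_0=aR^2$.

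\smallskip
\noindent{\bf Claim 1.} Let $(w,\psi)$ and $(\tilde w,\tilde\psi)$ be limit pairs and let $\delta\ge0$. If $w\le\tilde w$ on $\Sigma$ and $\psi\ge\tilde\psi-\delta$ on $\{w>\tilde w\}$, then $w\le\tilde w+C_0\delta$.

\smallskip
Let $\delta'>\delta$ and suppose that $z=w-\tilde w+a\delta'(|x|^2-R^2)$ has a positive maximum. Define $z_j$ in the same way from the approximating functions. A subsequence of maximum points $x_j$ of $z_j$ converges to a maximum point $x_0$ of $z$. We have $w(x_0)>\tilde w(x_0)$, so $x_0\in\Omega$. For large $j$ it follows that $D^2\tilde w_j\ge D^2w_j+2a\delta'I$ at $x_j$. By Lemma~\ref{quot},
\[
\e Q(D^2\tilde w_j)\ge\e Q(D^2w_j)+\delta'\qquad\text{at }x_j .
\]
Hence $\tilde\psi(x_0)\ge\psi(x_0)+\delta'$, a contradiction. So $z\le0$, and Claim~1 follows on letting $\delta'\to\delta$.

\smallskip
\noindent{\bf Claim 2.} For every $t\ge0$ and $g\in C(\overline\Omega)$ there is a unique $w=S_tg\in C(\overline\Omega)$ such that $w=1$ on $\Sigma$ and $(w,(tw+g)_+)$ is a limit pair.

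\smallskip
Suppose that $w,\tilde w$ are solutions for $g,\tilde g$. On $\{w>\tilde w\}$ we have $(tw+g)_+\ge(t\tilde w+\tilde g)_+-\|g-\tilde g\|_\infty$. By Claim~1 and symmetry,
\begin{equation}\label{lip}
\|w-\tilde w\|_\infty\le C_0\|g-\tilde g\|_\infty ,
\end{equation}
and in particular solutions are unique. For $t=0$, approximate $g_+$ uniformly by positive smooth functions and apply Theorem~\ref{tru}. By \eqref{lip} the solutions form a Cauchy sequence, so $S_0g$ exists. Now assume that $S_t$ is defined on all of $C(\overline\Omega)$, and let $0<\tau\le1/(2C_0)$. By \eqref{lip} the map $w\mapsto S_t(\tau w+g)$ is a contraction of $C(\overline\Omega)$, and its fixed point is $S_{t+\tau}g$. Every $t$ is reached in finitely many such steps, which proves Claim~2.

\smallskip
Let $w_*=S_10$. The function $\underline w=\exp(a(|x|^2-R^2))\le1$ satisfies $D^2\underline w\ge2a\underline wI$. It is therefore admissible, with $\e Q(D^2\underline w)\ge\underline w$. On $\{\underline w>w_*\}$ we have $\underline w\ge(w_*)_+$, so Claim~1 gives $w_*\ge\underline w\ge e^{-C_0}$. Thus $(w_*,w_*)$ is a limit pair.

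For $\eta>0$ choose a smooth $\psi$ with $w_*+\eta\le\psi\le w_*+2\eta$. Let $w$ be the admissible solution of $\e Q(D^2w)=\psi$ with $w=1$ on $\Sigma$. Claim~1 gives $w_*-2C_0\eta\le w\le w_*$, and hence
\[
w\ge e^{-C_0}-2C_0\eta,\qquad \eta\le\psi-w\le2(1+C_0)\eta .
\]
For small $\eta$ we obtain $w>0$ and \eqref{approx}. Since $\Delta w>0$, the maximum principle and Hopf's lemma give $w<1$ in $\Omega$ and $Dw\ne0$ on $\Sigma$.

Finally, take $\chi\in C_c^\infty(\Omega)$ equal to one near the critical set of $w$. Replace $w$ by $w-\chi\langle p,x\rangle$, where $p$ is a small regular value of $Dw$. All critical points are then nondegenerate, and the other properties persist.
\end{proof}

For this $w$ we set
\[
u=\e\log w,\quad s_*=\min u,\quad \Omega_s=\{u<s\},\quad \Sigma_s=\{u=s\},\quad v=\frac1{|Du|}.
\]
Then $\Omega_0=\Omega$, all but finitely many $s\in(s_*,0]$ are regular values, and $\Sigma_s$ moves outward with speed $v$ as $s$ increases. We write $\A_j(s)$, $r(s)$ and $\D(s)$ for the quantities attached to $\Omega_s$.

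\begin{lem}\label{levels}
For every regular value $s\in(s_*,0]$, the domain $\Omega_s$ is strictly $(k+1)$-convex and $v\le F$ on $\Sigma_s$. The functions $\A_{k-1}(s)$ and $\A_k(s)$ extend to continuous nondecreasing functions on $[s_*,0]$ that vanish at $s_*$ and satisfy
\begin{equation}\label{mink}
\A_{k-1}(s)\le R\,\A_k(s).
\end{equation}
\end{lem}

\begin{proof}
Let $M=D^2w$ and $\nu=Dw/|Dw|$. The restriction of $M$ to $\nu^\perp$ is $|Dw|h$, so $h\in\Gamma_{k+1}^+$. By Lemma~\ref{quot} and \eqref{newton},
\[
Q(M)\le\lim_{t\to\infty}Q(M+t\,\nu\otimes\nu)=|Dw|F.
\]
With \eqref{approx} this gives $w\le\e|Dw|F=w|Du|F$, that is, $v\le F$.

Near a critical point $x_0$, nondegeneracy gives $|h|\le C/|x-x_0|$. By the Morse lemma the level sets near $x_0$ are quadrics in suitable coordinates, so $|\Sigma_s\cap B_\rho(x_0)|\le C\rho^n$ uniformly in $s$. Summing over dyadic annuli, we find
\[
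\int_{\Sigma_s\cap B_\rho(x_0)}|H_j|\,d\mu\le C\rho^{n-j}\qquad(0\le j\le n-1).
\]
Away from the critical points the level sets depend smoothly on $s$. Hence $\A_{k-1}$ and $\A_k$ extend continuously and vanish at $s_*$. They are nondecreasing by \eqref{var}. The Minkowski formula $\int_{\Sigma_s}H_{k-1}\,d\mu=\int_{\Sigma_s}H_k\langle x,\nu\rangle\,d\mu$ gives \eqref{mink} at regular values, and continuity gives it for all $s$.
\end{proof}

\section{The monotonicity of the deficit}

We first prove Theorem~\ref{main2}, which concerns a single hypersurface. We then estimate the difference between $v$ and $F$.

\subsection{The determinant of the Newton tensor}

For $h\in\Gamma_m^+$ let $P=T_{m-1}(h)/\binom{n-1}{m-1}$. Its eigenvalues are $p_i=\frac nm\,\partial H_m/\partial\kappa_i>0$, and \eqref{newton} gives
\begin{equation}\label{trP}
\tr P=nH_{m-1},\qquad \tr(Ph)=nH_m .
\end{equation}
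The following lemma improves the known bound $\det P\ge H_m^{n(m-1)/m}$ used in \cite{Pham}.

\begin{lem}\label{det}
If $1\le m\le n$ and $\kappa\in\Gamma_m^+$, then
\[
\det P\ge H_m^{m-1}H_{m-1}^{n-m}.
\]
\end{lem}

\begin{proof}
Both sides are homogeneous of degree $n(m-1)$, so we may assume $H_m(\kappa)=H_{m-1}(\kappa)=a$. Put $y_i=a/p_i>0$. The assertion $\det P\ge a^{n-1}$ is then equivalent to $y_1\cdots y_n\le a$.

Let $\mathbf 1=(1,\dots,1)$, and for $m\le j\le n$ define
\[
g_j(t)=H_j(y-t\mathbf 1),\qquad t_j=\sup\{t\mid y-t\mathbf 1\in\Gamma_j^+\}.
\]
Then $0<t_n\le\dots\le t_m<\infty$ and $y-t\mathbf 1\in\Gamma_j^+$ for all $t<t_j$. Moreover $g_j(t_j)=0$ and $g_{j+1}'=-(j+1)g_j$. For $t<t_m$, \eqref{garding} and \eqref{trP} give
\[
0<a^{\frac{m-1}m}g_m(t)^{\frac1m}\le\frac1n\sum_ip_i(y_i-t)=a(1-t).
\]
Hence $t_m\le1$, and the inequality
\begin{equation}\label{gj}
g_j(t)\le a(1-t)^j\qquad\text{for all }t<t_j
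\end{equation}
holds for $j=m$. If it holds for some $j<n$, then for $t<t_{j+1}$ we get
\[
g_{j+1}(t)=(j+1)\int_t^{t_{j+1}}g_j(\tau)\,d\tau\le(j+1)a\int_t^1(1-\tau)^j\,d\tau=a(1-t)^{j+1}.
\]
So \eqref{gj} holds for $j=n$. At $t=0$ it reads $y_1\cdots y_n\le a$.
\end{proof}

\subsection{An ABP estimate}

\begin{prop}\label{abp}
If $\Omega$ is strictly $m$-convex, then
\[
\frac1{\omega_n}\int_\Sigma(H_m\det P)^{\frac1n}\,d\mu\le\A_m(\Omega)^{1+\frac1n}.
\]
\end{prop}

\begin{proof}
We follow the method of \cite{Br,Pham}. Since $t\mapsto t^{1+1/n}$ is superadditive, it suffices to treat each component of $\Sigma$ separately, so assume that $\Sigma$ is connected. Let $f=\lambda(H_m\det P)^{1/n}$, with $\lambda>0$ chosen so that $\int_\Sigma f\,d\mu=\int_\Sigma H_m\,d\mu$. As $P$ is positive definite, there is a smooth function $\varphi$ on $\Sigma$ with
\[
\Div(P\nabla\varphi)=n(f-H_m).
\]
For $(x,t)\in\Sigma\times\R$ put
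\[
\Phi(x,t)=\nabla\varphi(x)+t\nu(x),\qquad B(x,t)=\nabla^2\varphi(x)+t\,h(x).
\]
The tangential part of $d_x\Phi$ is $B$, and $\partial_t\Phi=\nu$. So the Jacobian of $\Phi$ is $\det B$.

Let $U=\{(x,t)\mid t<1,\ B(x,t)\ge0\}$. Given $\xi\in\R^{n+1}$ with $|\xi|<1$, let $x$ minimize $\varphi-\langle\cdot,\xi\rangle$ on $\Sigma$, and put $t=\langle\xi,\nu(x)\rangle$. The first and second order conditions at $x$ say that $\Phi(x,t)=\xi$ and $B(x,t)\ge0$. Hence $\Phi(U)$ contains the open unit ball.

Since $\Div P=0$, \eqref{trP} gives $\frac1n\tr(PB)=f-(1-t)H_m$. On $U$, the arithmetic--geometric mean inequality for $P^{1/2}BP^{1/2}$ yields
\[
0\le\det P\,\det B\le\big(f-(1-t)H_m\big)_+^n .
\]
By the area formula,
\[
\frac{\omega_n}{n+1}\le\int_\Sigma\int_{-\infty}^1\frac{(f-(1-t)H_m)_+^n}{\det P}\,dt\,d\mu
=\frac1{n+1}\int_\Sigma\frac{f^{n+1}}{H_m\det P}\,d\mu
=\frac{\lambda^n}{n+1}\int_\Sigma H_m\,d\mu .
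\]
Thus $\lambda^{-1}\le\A_m^{1/n}$. The left side of the asserted inequality equals $\lambda^{-1}\A_m$, so the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main2}]
By Lemma~\ref{det} we have $H_m\det P\ge H_m^mH_{m-1}^{n-m}$, so \eqref{frac} follows from Proposition~\ref{abp}. For a ball of radius $\rho$ both sides equal $\rho^{(n-m)(n+1)/n}$.
\end{proof}

\begin{cor}\label{sign}
If $\Omega$ is strictly $(k+1)$-convex, then
\begin{equation}\label{signeq}
\int_\Sigma H_{k+1}\big(1-(rF)^{-\frac1n}\big)\,d\mu\ge0 .
\end{equation}
\end{cor}

\begin{proof}
Let $\mathbb E$ denote the average over $\Sigma$ with respect to the measure $H_{k+1}\,d\mu$, and put $Y=(rF)^{-1/n}$. Theorem~\ref{main2} with $m=k+1$ and the definition of $F$ give, respectively,
\[
\big(\mathbb E[Y^{n-k-1}]\big)^n\le r^{-(n-k-1)}\A_{k+1},\qquad
\mathbb E[Y^n]=\frac{\A_k}{r\A_{k+1}} .
\]
By Jensen's inequality, $(\mathbb E[Y])^j\le\mathbb E[Y^j]$ for every integer $j\ge0$. Therefore
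\[
(\mathbb E[Y])^{n(n-k)}\le\big(\mathbb E[Y^{n-k-1}]\big)^n\,\mathbb E[Y^n]\le r^{-(n-k)}\A_k=1 .
\]
So $\mathbb E[Y]\le1$, which is \eqref{signeq}.
\end{proof}

Since $b-1\ge n(1-b^{-1/n})$ for $b>0$, the corollary gives the sign that we wanted in Section~2.

\subsection{Convergence of the speed}

We return to the setting of Section~3. For regular values $s$ define
\[
E(s)=\frac1{\omega_n}\int_{\Sigma_s}H_{k+1}\,v^{-k-2}\Big(1-\frac vF\Big)\,d\mu .
\]
By Lemma~\ref{levels}, $E(s)\ge0$.

\begin{prop}\label{defect}
There is a constant $C_\Omega$, independent of $\e$ and of the choice of $w$, such that
\[
\int_{s_*}^0E(s)\,ds\le C_\Omega\,\e .
\]
\end{prop}

\begin{proof}
Let $j\in\{k,k+1\}$, and let $\kappa$ denote the principal curvatures of the level set through a given point. By \eqref{newton},
\[
\langle T_j(D^2w)Dw,Dw\rangle=|Dw|^{j+2}\s_j(\kappa),
\]
where the right side is understood to be zero at critical points. Since $T_j(D^2w)$ is divergence free,
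\[
\frac1{j+1}\Div\big(w^{-j-1}T_j(D^2w)Dw\big)=w^{-j-1}\s_{j+1}(D^2w)-w^{-j-2}|Dw|^{j+2}\s_j(\kappa).
\]
Put
\[
I_j=\int_\Omega|Du|^{j+2}\s_j(\kappa)\,dx,\qquad
b_j=\frac1{j+1}\int_\Sigma|Du|^{j+1}\s_j(\kappa)\,d\mu .
\]
Integrating over $\Omega$, and using $\e|Dw|=w|Du|$ and $w=1$ on $\Sigma$, we obtain
\begin{equation}\label{id1}
\int_\Omega w^{-j-1}\s_{j+1}(D^2w)\,dx=\e^{-j-2}(I_j+\e b_j).
\end{equation}
The same computation without the weight gives
\begin{equation}\label{id2}
\int_\Omega\s_{k+1}(D^2w)\,dx=\e^{-k-1}b_k .
\end{equation}
Now multiply the second inequality in \eqref{approx} by $\e^{k+2}w^{-k-2}\s_{k+1}(D^2w)$ and integrate. By \eqref{id1} and \eqref{id2}, the result is
\[
c\,(I_{k+1}+\e b_{k+1})\le I_k+2\e b_k .
\]
Since $c\,\s_{k+1}(\kappa)=\binom nkH_{k+1}$, the coarea formula gives
\[
\omega_n\binom nk\int_{s_*}^0E(s)\,ds=cI_{k+1}-I_k\le\e\,(2b_k-c\,b_{k+1}).
\]
Finally,
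\[
2b_k-c\,b_{k+1}\le\int_\Sigma\ \sup_{q>0}\Big(\frac{2\s_k(\kappa)}{k+1}\,q^{k+1}-\frac{c\,\s_{k+1}(\kappa)}{k+2}\,q^{k+2}\Big)\,d\mu .
\]
The right side depends only on $\Omega$ and $k$. It is finite because $\s_{k+1}(\kappa)$ has a positive minimum on $\Sigma$.
\end{proof}

\begin{prop}\label{mono}
There is a constant $C_1=C_1(n,k)$ such that, for every regular value $s$,
\[
\D'(s)\ge-C_1\,r(s)^{-k-2}E(s).
\]
\end{prop}

\begin{proof}
We claim that for $0<a\le b$,
\begin{equation}\label{elem}
a-\frac ab\ge n\big(1-b^{-\frac1n}\big)-n(n+1)^{k+2}a^{-k-2}\Big(1-\frac ab\Big).
\end{equation}
The left side is at least $a-1$. If $a\ge n+1$, then $a-1\ge n$ and \eqref{elem} is clear. If $a<n+1$, we combine $a-1\ge n(1-a^{-1/n})$ with
\[
a^{-\frac1n}-b^{-\frac1n}=a^{-\frac1n}\Big(1-\Big(\frac ab\Big)^{\frac1n}\Big)
\le(n+1)^{k+2}a^{-k-2}\Big(1-\frac ab\Big).
\]
This proves \eqref{elem}. By \eqref{varD},
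\[
\D'(s)=\frac{n-k+1}{\omega_n}\int_{\Sigma_s}H_{k+1}\Big(rv-\frac vF\Big)\,d\mu .
\]
Lemma~\ref{levels} allows us to apply \eqref{elem} with $a=rv$ and $b=rF$. By Corollary~\ref{sign} for $\Omega_s$, the first term on the right of \eqref{elem} makes a nonnegative contribution. The second term gives the assertion with $C_1=n(n-k+1)(n+1)^{k+2}$.
\end{proof}

\section{Proof of Theorem \ref{main}}

The passage from strict to weak $(k+1)$-convexity rests on a simple approximation.

\begin{lem}\label{strict}
Every $m$-convex domain is a smooth limit of strictly $m$-convex domains.
\end{lem}

\begin{proof}
Let $\phi=|x|^2/2$, and move $\Sigma$ to $\{x-t\phi\nu\mid x\in\Sigma\}$ for small $t>0$. The derivative of the Weingarten map at $t=0$ is
\[
\nabla^2\phi+\phi h^2=I-\langle x,\nu\rangle h+\tfrac12|x|^2h^2\ge\tfrac12I .
\]
For small $t$, the ordered principal curvatures therefore satisfy $\kappa_i(t)\ge\kappa_i+t/4$ on all of $\Sigma$. Hence $\kappa(t)\in\Gamma_m^+$.
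\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
\emph{The inequality.} By Lemma~\ref{strict} we may assume that $\Omega$ is strictly $(k+1)$-convex. Fix $0<\delta<r(\Omega)$. For $\e>0$ let $\Omega_s$ be the family constructed in Section~3. By Lemma~\ref{levels} there is $s_0\in(s_*,0)$ with $r(s_0)=\delta$, and $r(s)\ge\delta$ for $s\ge s_0$. By \eqref{mink},
\[
\D(s_0)\ge-\A_{k-1}(s_0)\ge-R\,\delta^{n-k}.
\]
The function $\D$ is continuous on $[s_0,0]$ and smooth outside a finite set. So Propositions~\ref{mono} and~\ref{defect} give
\[
\D(\Omega)=\D(0)\ge-R\,\delta^{n-k}-C_1C_\Omega\,\delta^{-k-2}\,\e .
\]
Letting first $\e\to0$ and then $\delta\to0$, we obtain $\D(\Omega)\ge0$. This is \eqref{consec}.

A $(k+1)$-convex domain is $(j+1)$-convex for every $1\le j\le k$, so \eqref{consec} also holds with $j$ in place of $k$. Together with the isoperimetric inequality, this gives \eqref{AF} for all $-1\le l<k$.

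\smallskip
\emph{The equality case.} Balls give equality. Conversely, suppose that $\Omega$ is $(k+1)$-convex and that equality holds in \eqref{AF} for some $l<k$. Then all the intermediate inequalities are equalities, so $\D(\Omega)=0$. Thus $\Omega$ minimizes $\D$ among $(k+1)$-convex domains.

We use a variation argument in the spirit of \cite{GL}. Let $\Sigma_+$ be the open subset of $\Sigma$ on which $\kappa\in\Gamma_{k+1}^+$. Small normal variations with compact support in $\Sigma_+$ preserve $(k+1)$-convexity. By \eqref{varD},
\[
rH_{k+1}=H_k\qquad\text{on }\Sigma_+ .
\]
Now \eqref{NM} gives $H_j\ge r^{-j}$ on $\Sigma_+$ for $1\le j\le k+1$, so $\Sigma_+$ is closed.

On any component of $\Sigma$, consider a point farthest from the origin. The principal curvatures there are nonzero and have the same sign, and this sign is positive because $H_1\ge0$. So $\Sigma_+$ meets every component, and $\Sigma_+=\Sigma$.

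By \eqref{NM} again, $rH_k\ge H_{k-1}$ on $\Sigma$. On the other hand,
\[
\frac1{\omega_n}\int_\Sigma(rH_k-H_{k-1})\,d\mu=\D(\Omega)=0 .
\]
Hence $H_k/H_{k-1}=H_{k+1}/H_k=1/r$ everywhere, which forces $\kappa_1=\dots=\kappa_n=1/r$. Each component of $\Sigma$ is therefore a sphere of radius $r$ and contributes $r^{n-k}$ to $\A_k$. Since $\A_k=r^{n-k}$, there is only one component, and $\Omega$ is a ball.
\end{proof}

\section{Examples}\label{sec:ex}

Tubes show how large the class in Theorem~\ref{main} is, and also what happens when the curvature assumption is weakened.

Let $Z\subset\R^{n+1}$ be a closed embedded submanifold of dimension $p\le n$, and let $Z_\rho$ be its $\rho$-neighbourhood. For small $\rho$, the boundary of $Z_\rho$ has $n-p$ principal curvatures equal to $1/\rho$, while the others stay bounded. So $Z_\rho$ is strictly $(n-p)$-convex, where $0$-convexity means no condition. Theorem~\ref{main} therefore applies to thin tubes around any closed submanifold of dimension at most $n-k-1$. For $p\ge1$ these tubes are not contractible, and in particular they are not star-shaped.

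Nor does $(k+1)$-convexity imply that a domain is outward minimizing. The unit cube contains $N^{n+1}$ disjoint balls of radius $1/(3N)$. Their union is $n$-convex, and its boundary area tends to infinity with $N$.

In the other direction, $(k-1)$-convexity is not enough, even with a worse constant.

\begin{prop}
Let $1\le k\le n-1$. There are strictly $(k-1)$-convex domains along which $\A_k$ tends to zero while $\A_{k-1}$ tends to a positive limit.
\end{prop}

\begin{proof}
Let $p=n-k+1$, and let $Z$ be the unit sphere of $\R^{p+1}\subset\R^{n+1}$. For small $\rho$ the tube $Z_\rho$ is strictly $(k-1)$-convex. Parametrize its boundary by $(\theta,\eta)\in\Sp^p\times\Sp^{k-1}$, where $\eta$ is the unit normal to $Z$ at $\theta$, and let $\eta_0$ be the component of $\eta$ along $\theta$. The principal curvatures are $1/\rho$, with multiplicity $k-1$, and $\eta_0/(1+\rho\eta_0)$, with multiplicity $p$. The area element is $\rho^{k-1}(1+\rho\eta_0)^p\,d\theta\,d\eta$. Hence
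\[
\sum_{j=0}^nt^j\int_{\partial Z_\rho}\s_j\,d\mu
=\omega_p(\rho+t)^{k-1}\int_{\Sp^{k-1}}\big(1+(\rho+t)\eta_0\big)^p\,d\eta .
\]
Since $\eta_0$ has mean zero, as $\rho\to0$ this polynomial converges to one of the form $\omega_p\omega_{k-1}t^{k-1}+O(t^{k+1})$. Comparing the coefficients of $t^{k-1}$ and $t^k$ proves the proposition.
\end{proof}

Thus \eqref{consec} is true in $\overline{\Gamma_{k+1}^+}$ and false in $\Gamma_{k-1}^+$, and only the cone $\Gamma_k^+$ is left undecided. By Lemma~\ref{quot}, the flow \eqref{flow} is still weakly parabolic there. However, it moves outward where $H_{k+1}<0$, so the construction of Section~3 no longer applies.

\end{document}
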